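\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{nthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\renewcommand{\L}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ns}[1]{{}^*\!#1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
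\DeclareMathOperator{\wtr}{wtr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ac}{ac}

\title{Arc spaces, weights and Lipschitz invariance\\ of the motivic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the virtual Poincar\'e polynomial of the space of truncated arcs on a complex analytic germ depends only on the outer Lipschitz geometry of the germ. The dimension and the singularities are arbitrary, and the homeomorphisms need be neither subanalytic nor arc-analytic. The same holds for the contact loci of ideals and, equivariantly for the monodromy, for those of functions.

It follows that the Poincar\'e realizations of the motivic measure and of the motivic zeta functions are bi-Lipschitz invariants. So are the dimensions of local jet schemes and the Mather minimal log discrepancies. The corresponding statements fail for the Hodge--Deligne polynomial, for the inner metric, and over the reals.
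\end{abstract}

{\footnotesize\noindent 2020 Mathematics Subject Classification. Primary: 14E18. Secondary: 14B05, 32S35, 32S60, 51F30.\\
Keywords: arc spaces, motivic measure, Lipschitz maps, virtual Poincar\'e polynomial, weight filtration, Reidemeister trace.}

\tableofcontents

\section{Introduction}
The aim of this paper is to show that the Lipschitz geometry of a complex singularity determines the virtual Betti numbers of its spaces of arcs.

The Lipschitz classification of complex analytic sets is finer than the topological one but, by Mostowski's theorem \cite{Mos85}, still has no continuous moduli. Much is known about it for curves and surfaces, see for instance \cite{BNP14}. In higher dimension, few invariants of algebraic geometry are known to be Lipschitz invariants. Smoothness is one \cite{Sam16} and the log canonical threshold is another \cite{BF14}, whereas the multiplicity is not \cite{BFSV20}.

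Arc spaces are a rich source of invariants: the motivic measure and the geometric Poincar\'e series \cite{DL99}, motivic zeta functions \cite{DL98}, and minimal log discrepancies \cite{EMY03,Ish13}. Even the coarsest of the zeta functions is not a topological invariant \cite{ACLM02}.

A link between the two subjects was found by Campesato, Fukui, Kurdyka and Parusi\'nski \cite{CFKP19}. They built a real motivic measure from the virtual Poincar\'e polynomial. They then proved that a semialgebraic, generically arc-analytic homeomorphism between germs of equal measure is inner Lipschitz as soon as its inverse is. Such a map acts on arcs, so a change of variables formula is available. A general bi-Lipschitz homeomorphism does not act on arcs, and one may ask whether it preserves the measure nevertheless.

The closest result we know is due to Bradley-Williams and Halupczok \cite{BH22}: the motivic measure is preserved by risometries. These are infinitesimal perturbations of translations over a valued field, and unlike bi-Lipschitz maps they preserve the algebraic structure of tangent cones. For surfaces, Ratajczak \cite{Rat26} expressed the motivic local density in terms of a resolution and its inner rates.

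We answer the question positively for complex germs. Below, $\beta$ is the virtual Poincar\'e polynomial, $\L(X,x)$ is the space of arcs on $X$ centered at $x$, and $\pi_n$ is the truncation at order $n$. The full statements are Theorems \ref{thm:main} and \ref{thm:mon} and Corollary \ref{cor:measure}.

\begin{nthm}
Let $h:(X,x)\to(X',x')$ be a homeomorphism of complex analytic germs which is bi-Lipschitz for the outer metric.
\begin{enumerate}
\item For every $n$ we have $\beta(\pi_n\L(X,x))=\beta(\pi_n\L(X',x'))$. If the germs are algebraic and of pure dimension, their motivic measures satisfy
$$\beta\big(\mu(\L(X,x))\big)=\beta\big(\mu(\L(X',x'))\big).$$
\item The same holds for the arcs with prescribed orders of contact along ideals whose norms correspond under $h$ up to bounded factors.
\item If $f=f'\circ h$ for holomorphic germs $f,f'$, the same holds for the arcs with $f(\gamma(t))=t^m+\cdots$, equivariantly for the monodromy.
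\end{enumerate}
\end{nthm}

In particular, bi-Lipschitz contact equivalence preserves the dimensions of the local jet schemes of a hypersurface and, for a normal one, its minimal log discrepancy (Corollary \ref{cor:mld}). Remarks \ref{rem:hodge} and \ref{rem:real} show that the theorem is sharp in three respects.

For the proof, we evaluate arcs at an infinitesimal number $\tau$. A jet of order $k$ then becomes a ball of radius $\tau^k$, and $h$ acts on balls. We argue by induction on the radius. This scheme, and the idea of stratifying each ball by a triviality dimension, come from \cite{BH22}. Two new difficulties appear.

First, $\beta$ is not a topological invariant, and it is not multiplicative in fibrations. We therefore have to follow weights and monodromies together. Weights are not topological even on links of singularities \cite{SS84}. In Section \ref{sec:weights} we show that bi-Lipschitz maps preserve them to the extent we need.

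Second, $h$ does not send the ball of a jet to the ball of a jet. Power series are the fixed points of the Galois action on Puiseux series, a point of view used in \cite{HL15}, but $h$ does not commute with this action. In Section \ref{sec:loops} we recover each loop of fixed points, up to homotopy, from a Reidemeister trace reduced modulo the order of the action.

\section{Geometric framework}
Analytic germs are complex and reduced. They carry the outer metric, which is independent of the embedding up to bi-Lipschitz equivalence. Coefficients are rational unless stated otherwise. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

The virtual Poincar\'e polynomial of a complex algebraic variety is
$$\beta(Z)=\sum_{k,w}(-1)^k\dim\Gr^W_wH^k_c(Z)\,(-u)^w .$$
It extends additively to constructible sets. Its degree is $2\dim Z$, and its leading coefficient is the number of components of maximal dimension.

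We denote by $\L(X,x)$ the set of holomorphic germs $(\C,0)\to(X,x)$. For an ideal $\fa=(a_1,\dots,a_s)$ of the local ring of $(X,x)$, put $|\fa|=(\sum|a_j|^2)^{1/2}$. Given proper ideals $\fa_1,\dots,\fa_p$ and $m\in\N^p$, the \emph{contact locus} is
$$\Cont^m(\fa)=\{\gamma\in\L(X,x):\ \ord_t\gamma^*\fa_l=m_l\text{ for all }l\}.$$
For $p=0$ it is $\L(X,x)$.

We shall use the strong approximation theorem \cite{Art68,Wav75}: for every $n$ there is $\ell$ such that an arc through $x$ satisfying the equations of $X$ modulo $t^{\ell+1}$ agrees modulo $t^{n+1}$ with an element of $\L(X,x)$. With Chevalley's theorem, it shows that $\pi_n\Cont^m(\fa)$ is constructible. We also need the following three results.

\begin{thm}[{\cite{Mos85}, see also \cite[Proposition 1.5]{Par88}}]\label{thm:mos}
Given finitely many analytic germs in $(\C^N,0)$, there is an analytic stratification of a neighborhood of $0$ compatible with them, with skeleta $\Sigma^N\supset\dots\supset\Sigma^0=\{0\}$, and a constant $C$ with the following property. For $j\ge1$ and $y\in\Sigma^j\setminus\Sigma^{j-1}$, each $v\in T_y\Sigma^j$ extends to a vector field which is tangent to all strata, vanishes on $\Sigma^{j-1}$, and has Lipschitz constant at most $C|v|/\dist(y,\Sigma^{j-1})$.
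\end{thm}

\begin{thm}[\cite{Sam16}]\label{thm:sam}
An analytic germ which is bi-Lipschitz homeomorphic to $(\R^i,0)$ is smooth.
\end{thm}

\begin{thm}[\cite{Ver76}]\label{thm:ver}
A morphism of complex algebraic varieties is topologically locally trivial over a dense Zariski open subset of the target, compatibly with finitely many given constructible subsets of the source.
\end{thm}

If the data in Theorem \ref{thm:ver} are equivariant for a group action, the open subset may be taken invariant: replace it by the union of its translates.

\section{Weights and bi-Lipschitz maps}\label{sec:weights}
\subsection{Hodge modules}
By a \emph{variation} we mean a polarizable variation of rational Hodge structure on a smooth algebraic variety, with quasi-unipotent monodromy at infinity. We use the following parts of Saito's theory \cite{Sai88,Sai90}.
\begin{itemize}
\item The usual functors and nearby cycles lift to complexes of mixed Hodge modules. If such a complex has locally constant cohomology on a smooth variety, its cohomology sheaves are admissible variations of mixed Hodge structure.
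\item Pure modules are direct sums of intersection complexes of variations, and conversely. Their underlying perverse sheaves are semisimple.
\item If $M$ is pure of weight $w$ on $\C^N$, then $H^k(M_x)$ has weights $\le w+k$ and $H^k(\C^N,M)$ has weights $\ge w+k$.
\item The weight filtration on the nearby cycles of a pure module of weight $w+1$ is the monodromy filtration centered at $w$.
\end{itemize}

\begin{defn}
A local system is \emph{of Hodge type} if it is a direct summand of the local system of a variation.
\end{defn}

\begin{rem}\label{rem:type}
Such local systems are semisimple. If $V,V'$ are variations of weights $w,w'$ on $U$, the theorem of the fixed part shows that the space $\Hom(V,V')$ of morphisms of local systems is pure of weight $w'-w$, and that $\Hom(V,V')\otimes V\to V'$ is a morphism of variations. This has two consequences.

First, let $\Lambda$ be a summand of $V$ and let $Z\subset U$ be a subvariety. The filtration
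$$W_jH_c^k(Z,\Lambda)=H_c^k(Z,\Lambda)\cap W_{j+w}H_c^k(Z,V)$$
does not depend on $V$, and every morphism of local systems of Hodge type respects it.

Second, the central idempotents of $\Hom(V,V)$ are of type $(0,0)$, so the isotypic components of $V$ are variations. After tensoring with constant Hodge structures, we see that a local system of Hodge type has a multiple which underlies a variation of weight $0$.
\end{rem}

\subsection{Specialization to cones}
Let $\mathbb A$ be a family of bi-Lipschitz homeomorphisms of $\C^N$. By pull-back they define a family of algebraic structures on one topological space. A set is \emph{$\mathbb A$-algebraic}, and a complex is \emph{$\mathbb A$-constructible}, if it is so for each of these structures.

\begin{lemma}\label{lem:common}
An $\mathbb A$-constructible complex has locally constant cohomology along a finite partition into smooth, locally closed $\mathbb A$-algebraic sets. Its perverse truncations do not depend on the structure. Neither do the subobjects of an $\mathbb A$-constructible perverse sheaf, nor the intersection complex of a local system on a smooth $\mathbb A$-algebraic set.
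\end{lemma}
\begin{proof}
By Theorem \ref{thm:sam}, the smooth locus of an $\mathbb A$-algebraic set $Z$ is the same for all structures. Hence so are its irreducible components. Consider the largest open subset of $Z_{\rm reg}$ on which a given $\mathbb A$-constructible complex has locally constant cohomology. For each structure it is a union of strata of a Whitney stratification, so it is Zariski open and dense. The partition is obtained by induction on the dimension.

Direct and inverse images by locally closed $\mathbb A$-algebraic inclusions preserve $\mathbb A$-constructibility. So the gluing construction of \cite{BBD82} gives the same truncations and intermediate extensions for all structures. The simple objects of the common heart are intersection complexes of irreducible local systems. They remain simple for each structure, so the common heart is stable under subobjects.
\end{proof}

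A constructible complex on $\C^N$ is \emph{monodromic} if its cohomology is locally constant on the orbits of $\C^*$. Transport around these orbits is then a functorial automorphism. Subquotients of monodromic perverse sheaves are monodromic \cite{Ver83}.

\begin{lemma}\label{lem:orbit}
Let $\mathbb A$ consist of two homeomorphisms fixing $0$. Let $Z$ be an irreducible $\mathbb A$-algebraic set, and let $S\subset Z\setminus\{0\}$ be a smooth dense $\mathbb A$-algebraic open subset, invariant under both actions of $\C^*$. Then every class $\xi\in W_1H^1(S)$ for the first structure vanishes on the circle orbits of the second.
\end{lemma}
\begin{proof}
Let $j:S\to Z$ be the inclusion and let $Y\subset Z$ be the support of the section of $R^1j_*\Q$ defined by $\xi$. It is $\mathbb A$-algebraic and invariant under both actions. For the first structure, $\xi$ extends to any smooth compactification of $S$ \cite{Del71}, hence to the smooth locus of the normalization of $Z$. Thus $Y$ has codimension at least $2$ in $Z$. If $\dim Z=1$, then $Y$ is empty and $\xi$ vanishes on small orbits.

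Otherwise, use the second structure and cut $Z$ by a generic linear space. We obtain a cone over a projective curve, which meets $S$ densely and meets $Y$ at most at $0$. Let $L$ be the tautological $\C^*$-bundle over the normalization of this curve. The class $\xi$ is defined outside finitely many fibers of $L$ and vanishes near each of their points, so it extends to $L$. As $L$ has non-zero degree, its fiber is a torsion class in $H_1(L,\Z)$.
\end{proof}

The next proof compares the filtrations of two commuting nilpotent operators. It is inspired by \cite{CK82}.

\begin{prop}\label{prop:pure}
Let $M,M'$ be pure Hodge modules of weight $w$ on $\C^N$, and let $h$ be a bi-Lipschitz homeomorphism of $\C^N$. An isomorphism $M\simeq h^*M'$ of the underlying complexes respects the weight filtrations on the stalks $H^k(M_x)$, on $H^k(\C^N,M)$ and on $H^k_c(\C^N,M)$.
\end{prop}
\begin{proof}
The last case follows from the second by Verdier duality. For $s\in\C^*$, put $m(y,s)=m_s(y)=x+sy$ in the first case and $m_s(y)=y/s$ in the second. Let $G$ be the perverse nearby cycles of $m^*M[1]$ along $s=0$. Define $m'$ and $G'$ in the same way from $M'$ and $h(x)$.

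\emph{Step 1: reduction to $G$.} The map $m$ is invariant under $(y,s)\mapsto(\lambda y,\lambda^{\mp1}s)$. Hence $G$ is monodromic, and the monodromy of nearby cycles is the transport around the orbits or its inverse \cite{Ver83}. If $\cN$ is the logarithm of its unipotent part, the weight filtration $W$ of $G$ is the monodromy filtration of $\cN$ centered at $w$.

Adjunction gives a morphism $G_0\to M_x$, respectively $R\Gamma(\C^N,M)\to G_0$, of complexes of mixed Hodge structures. It is an isomorphism, because $G_0$ is the cohomology of $M$ on a small, respectively large, ball.

If $P$ is pure of weight $v$ and monodromic, then $H^k(P_0)=H^k(\C^N,P)$ is pure of weight $v+k$. Therefore $W_{v+k}H^k(G_0)$ is the image of $H^k((W_vG)_0)$. It is thus enough to identify $(G,W)$ with $(G',W')$, compatibly with the stalks at $0$, after an extension of the coefficient field.

\emph{Step 2: comparison of $G$ and $G'$.} By the Arzel\`a--Ascoli theorem, there are positive $s_n\to0$ such that $h_n=(m'_{s_n})^{-1}\circ h\circ m_{s_n}$ converges locally uniformly to a bi-Lipschitz homeomorphism $\bar h$ fixing $0$. The maps $h_n$ and $\bar h$ form a homeomorphism of $\C^N\times(\{s_n\}_n\cup\{0\})$.

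Let $j$ and $i$ be the inclusions of the parts $s\ne0$ and $s=0$ of this space, and put $\Psi=i^*Rj_*m^*M$. This is a complex of modules over the ring $\Q^\N$, and $\Psi\simeq\bar h^*\Psi'$. Let $\Bbbk$ be the quotient of $\Q^\N$ by a non-principal ultrafilter. It is a field, flat over $\Q^\N$.

Nearby cycles can be computed over the ray $s>0$, so restriction gives a morphism $G\otimes\Bbbk\to\Psi\otimes_{\Q^\N}\Bbbk$. It is an isomorphism on stalks: for a small ball $B$ centered at $y$ and all large $n$, the Milnor fibration identifies $H^k(B,m_{s_n}^*M)$ with $H^k(G_y)$. Hence
$$G\otimes\Bbbk\simeq\bar h^*G'\otimes\Bbbk .$$
The adjunction morphisms of Step 1 exist for $\Psi$ too, so at $0$ this is the isomorphism induced by $h$.

\emph{Step 3: $\cN'W_v\subset W_{v-2}$.} We now regard $G\otimes\Bbbk$ as one perverse sheaf for the two structures $\mathrm{id}$ and $\bar h$. By Lemma \ref{lem:common}, its subquotients are monodromic for both, and $\cN'$ acts on them functorially. Being nilpotent, $\cN'$ vanishes on the semisimple ones. So $\cN'W_v\subset W_{v-1}$, and we must show that the induced map $\nu:\Gr^W_v\to\Gr^W_{v-1}$ is zero.

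This map respects the decomposition by strict supports. Fix a support $Z$. We may assume $Z\neq\{0\}$, since transport is trivial at the origin. The summands with strict support $Z$ define a subquotient of $W_v/W_{v-2}$ in the category of mixed Hodge modules. Let $S$ be the largest open subset of $Z_{\rm reg}\setminus\{0\}$ on which it is a shifted local system. On $S$ we obtain an admissible extension
$$0\to V_1\to E\to V_2\to0$$
of variations of consecutive weights. Its class lies in $W_0H^1(S,\mathcal Hom(V_2,V_1))$. The constant part $H$ of $\mathcal Hom(V_2,V_1)$ is a direct summand of weight $-1$, so the corresponding component $e$ of the class lies in $W_1H^1(S)\otimes H$.

Let $z$ be a circle orbit of the second structure. It is central in $\pi_1(S)$, and the unipotent part of its action on $E$ is $1\pm\nu$, with $\nu\in H$. Split a fiber of $E$ compatibly with the semisimple part of $z$. The cocycle of the extension then takes the value $\pm\nu$ at $z$, so $\nu=\pm e(z)$. This vanishes by Lemma \ref{lem:orbit}.

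\emph{Step 4: $W=W'$.} By symmetry we also have $\cN W'_v\subset W'_{v-2}$. Shift both filtrations so that $w=0$, and suppose that $\cN^{l+1}=\cN'^{\,l+1}=0$. Then $W_{-l}=\operatorname{Im}\cN^l$ and $W_{l-1}=\ker\cN^l$, and likewise for $W'$. Step 3 gives $W'_{-l}\subset W_{-l}$ and $W_{l-1}\subset W'_{l-1}$. By symmetry these are equalities. We conclude by induction on $l$, applied to $W_{l-1}/W_{-l}$.
\end{proof}

\subsection{Traces on the weight graded pieces}
\begin{prop}\label{prop:trace}
Let $O,O'\subset\C^N$ be smooth, locally closed algebraic sets carrying variations $V,V'$ of weight $0$. Let $h,g$ be bi-Lipschitz homeomorphisms of $\C^N$ with $h(O)=O'$ and $g(O)=O$. Fix isomorphisms of local systems $V\simeq h^*V'$ and $V\simeq g^*V$. Use them to identify $H=H^k_c(O,V)$ with $H^k_c(O',V')$ and to let $g$ act on $H$. If $g$ preserves both weight filtrations $W$ and $W'$ of $H$, then
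$$\tr(g,\Gr^W_jH)=\tr(g,\Gr^{W'}_jH)\quad\text{for all }j.$$
\end{prop}
\begin{proof}
Let $\mathbb A$ be the family $(g^n,hg^n)_{n\in\Z}$. Vector spaces with a family of mixed Hodge structures indexed by $\mathbb A$ form an abelian category of finite length. Call an object \emph{balanced} if each of its simple factors is pure of a weight independent of the index. Balanced objects are stable under subquotients and extensions. An object whose weight filtrations all coincide is balanced.

Let $S$ be a smooth, locally closed $\mathbb A$-algebraic set. Let $\Lambda$ be a local system on $S$ which underlies, for each structure, a variation of the same weight. We claim that $H^*_c(S,\Lambda)$ is balanced, and argue by induction on $d=\dim S$. We may take $S$ connected. Let $P$ be the intersection complex of $\Lambda$ on $\overline S$, and consider
$$\cdots\to H^{k+d}_c(S,\Lambda)\to H^k_c(\overline S,P)\to H^k_c(\overline S\setminus S,P)\to\cdots$$
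The middle term is balanced by Proposition \ref{prop:pure}. Partition $\overline S\setminus S$ as in Lemma \ref{lem:common}. On each piece $S_1$, the sheaves $\mathcal H^a(P)$ are variations of mixed Hodge structure for every index. Their weight filtrations coincide, by Proposition \ref{prop:pure} for stalks. By induction the groups $H^*_c(S_1,\Gr^W_b\mathcal H^a(P))$ are balanced. The right-hand term is built from these groups by long exact sequences which respect all the Hodge structures. This proves the claim.

In particular $H$ is balanced. Since $g$ permutes the Hodge structures of $H$, it preserves its socle filtration. The graded pieces of this filtration are semisimple and balanced, so $W$ and $W'$ induce the same filtration on each of them. Summing the traces over these pieces gives the result.
\end{proof}

\section{Infinitesimal Lipschitz geometry}\label{sec:balls}
\begin{assumption}\label{ass}
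In this section and the next, $X$ and $X'$ are germs in $(\C^N,0)$, and $h$ is a bi-Lipschitz homeomorphism of $\C^N$ with $h(0)=0$ and $h(X)=X'$. The functions $\alpha_l,\alpha'_l$, for $1\le l\le p$, are distances to coordinate subspaces, and $\alpha_l'\circ h\asymp\alpha_l$ on $X$. Every construction is made for both $X$ and $X'$.
\end{assumption}

We work in an ultrapower of the usual universe, see \cite{Gol98}. An \emph{internal} object is a sequence of ordinary objects modulo the ultrafilter, and ordinary theorems apply to it term by term (\emph{transfer}). Continuity, connectedness and polyhedra are understood in this sense. Maps and homotopies are always internal, even when their target is not.

For positive numbers, $a\lesssim b$ now means that $a/b$ is finite, and $a\ll b$ that it is infinitesimal. An internal set of finite (respectively infinitesimal) numbers has a finite (respectively infinitesimal) bound. The standard part, denoted by $\st$, of a finitely bounded internal set is compact.

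\subsection{Balls and their strata}
For an infinitesimal point $x\in\ns{\C}^N$ and $0<\sigma\lesssim1$, put
$$b(x,\sigma)=\{y:|y-x|\ll\sigma\},\qquad B(x,\sigma)=\{y:|y-x|\lesssim\sigma\}.$$
The second ball is used only for $\sigma\ll1$. The \emph{reduction} $B(x,\sigma)\to\C^N$ is the map $y\mapsto\st((y-x)/\sigma)$. Its fibers are the balls $b(y,\sigma)$.

\begin{defn}
An \emph{isomorphism} $b(x,\sigma)\to b(x',\sigma)$ is an internal embedding $\varphi$ of $\{|y-x|<\varepsilon\sigma\}$, for some standard $\varepsilon>0$, such that:
\begin{itemize}
\item $\varphi$ is bi-Lipschitz with finite constant and $\varphi(x)\in b(x',\sigma)$;
\item $\varphi(y)\in X'$ if and only if $y\in X$, and in that case $\alpha'_l(\varphi(y))\asymp\alpha_l(y)$.
\end{itemize}
The same definition applies to two balls on the same side. An internal set $A$ is \emph{$\sigma$-homogeneous} if there is an internal family of isomorphisms from one ball $b(x,\sigma)$ to the balls $b(y,\sigma)$, $y\in A$.
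\end{defn}

By invariance of domain, $\varphi$ maps $b(x,\sigma)$ onto $b(x',\sigma)$. It restricts to isomorphisms of smaller balls. On each $B(y,\sigma')\subset b(x,\sigma)$ it reduces to a standard bi-Lipschitz homeomorphism of $\C^N$. The constants in an internal family of isomorphisms are automatically uniform. The map $h$ preserves homogeneity, and the union of two homogeneous sets which meet is homogeneous.

\begin{defn}
Let $\sigma\ll1$. An \emph{$i$-chart} at $(x,\sigma)$ is an internal embedding $\chi$ of
$$\{(a,z)\in\ns{\R}^i\times\ns{\R}^{2N-i}:\ |a|,|z|<\varepsilon\sigma\},\qquad\varepsilon>0\text{ standard},$$
which is bi-Lipschitz with finite constant and satisfies $\chi(0,0)=x$. We require that $\chi(a,z)\in X$ if and only if $\chi(0,z)\in X$, and in that case $\alpha_l(\chi(a,z))\asymp\alpha_l(\chi(0,z))$.

Let $\delta(x,\sigma)$ be the largest $i$ for which an $i$-chart exists, and put
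$$O_i(x,\sigma)=\{a\in\C^N:\ \delta(x+\sigma a,\sigma)=i\}.$$
\end{defn}

The number $\delta(x,\sigma)$ depends only on the isomorphism class of $b(x,\sigma)$, and it does not decrease when $\sigma$ decreases. In a chart, translations in the variable $a$ are isomorphisms.

Fix a stratification as in Theorem \ref{thm:mos}, compatible with $X$ and with the subspaces $\alpha_l=0$.

\begin{lemma}\label{lem:chart}
If $j<N$ and $b(x,\sigma)$ does not meet $\Sigma^j$, then $\delta(x,\sigma)\ge2j+2$.
\end{lemma}
\begin{proof}
Let $k>j$ be the least index such that the ball contains a point $y\in\Sigma^k$. Then $\dist(y,\Sigma^{k-1})\gtrsim\sigma$. Extend a real orthonormal basis $v_1,\dots,v_{2k}$ of $T_y\Sigma^k$ to stratified vector fields with Lipschitz constant $L/\sigma$, where $L$ is finite. For times at most $\varepsilon\sigma$, their flows $\Phi^1,\dots,\Phi^{2k}$ are $e^{L\varepsilon}$-bi-Lipschitz and preserve the strata. So they preserve $X$, and they preserve each $\alpha_l$ up to a finite factor. For $z$ orthogonal to $T_y\Sigma^k$, put
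$$\chi(a,z)=\Phi^1_{a_1}\circ\dots\circ\Phi^{2k}_{a_{2k}}(y+z).$$
This map differs from the isometry $y+\sum a_iv_i+z$ by a map with Lipschitz constant $O(L\varepsilon)$. For small $\varepsilon$ it is a $2k$-chart.
\end{proof}

For each $j<N$, choose finitely many linear maps $\pi:\C^N\to\C^{j+1}$, finite on $\Sigma^j$, such that each $(j+1)$-plane is mapped isomorphically by one of them. This is possible by compactness of the Grassmannian. For each $\pi$ choose a non-zero germ $f$ which factors through $\pi$ and vanishes on $\Sigma^j$. Let $\mathcal F_j$ be the set of these germs.

Put $f_\nu=\partial^\nu f/\nu!$. The \emph{initial form} of $f$ at $(x,\sigma)$ is
\begin{equation}\label{eq:init}
a\longmapsto\st\Big(f(x+\sigma a)\Big/\max_{|\nu|\le\ord f}|f_\nu(x)|\sigma^{|\nu|}\Big).
\end{equation}
Some $f_\nu$ with $|\nu|=\ord f$ is a unit, so the Taylor terms of higher degree are negligible. Hence the initial form is a non-zero polynomial in $\pi(a)$.

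Let $Z^j(x,\sigma)$ be the common zero set of the initial forms of $\mathcal F_j$. Put $Z^N=\C^N$ and $Z^{-1}=\varnothing$. We have $\dim Z^j\le j$, since otherwise some $\pi$ would be a submersion at a smooth point of $Z^j$. The reduction of $\Sigma^j\cap B(x,\sigma)$ lies in $Z^j$, so Lemma \ref{lem:chart} gives
\begin{equation}\label{eq:incl}
O_{\le2j+1}(x,\sigma)\subset Z^j(x,\sigma).
\end{equation}

\begin{prop}\label{prop:strata}
The sets $O_{\le i}=O_{\le i}(x,\sigma)$ are closed and algebraic, and $O_i$ is empty for odd $i$. The set $O_{2j}$ is smooth, and its closure is a union of $j$-dimensional irreducible components of $Z^j$. In the reduction of an $i$-chart centered over a point of $O_i$, the set $O_i$ is a finite union of leaves $z=\mathrm{const}$.
\end{prop}
\begin{proof}
In the reduction of an $i$-chart, $\delta$ is at least $i$ and does not depend on $a$. So each $O_{\le i}$ is closed, and $O_i$ is locally a union of $i$-dimensional leaves. By \eqref{eq:incl}, the $i$-dimensional Hausdorff measure of $O_i$ is locally finite, and it is zero for odd $i$. Hence $i=2j$ and the leaves are finite in number. In particular $O_{2j}$ is a Lipschitz manifold.

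Let $Z^\circ$ be the smooth $j$-dimensional part of $Z^j\setminus Z^{j-1}$. Then $O_{2j}\cap Z^\circ$ is closed in $Z^\circ$ by \eqref{eq:incl}, open in $Z^\circ$ by invariance of domain, and dense in $O_{2j}$ for dimension reasons. This describes the closure of $O_{2j}$ and shows that the sets $O_{\le i}$ are algebraic. Smoothness follows from Theorem \ref{thm:sam}.
\end{proof}

We shall shrink such charts so that $O_i$ consists of the single leaf $z=0$.

\subsection{Central points}
Fix two scales $\rho'\ll\rho\lesssim1$. We call $\sigma$ \emph{intermediate} if $\rho'\ll\sigma\ll\rho$.

\begin{defn}
A point $y$ is \emph{central} if, for each intermediate $\sigma$, the function $\delta(\cdot,\sigma)$ attains its minimum over $B(y,\sigma)$ at $y$. A point $x$ is \emph{conic} if all the sets $Z^j(x,\sigma)$ are cones for intermediate $\sigma$. We put
$$F_i(x)=\{y\in b(x,\rho):\ y\text{ is central and }\delta(y,\rho')=i\},\qquad F_i(A)=\bigcup_{x\in A}F_i(x).$$
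\end{defn}

Whether $y$ is central depends only on $B(y,\rho')$. Isomorphisms of balls of radius $\rho$ preserve central points and the sets $F_i$. If $x$ is conic and $\sigma$ is intermediate, the lowest non-empty stratum $O_i(x,\sigma)$ is a closed smooth cone, hence a linear subspace. So conic points are central.

A \emph{$\sigma$-slide} of an internal set $P$ is a deformation $(y,t)\mapsto y_t$, $t\in[0,1]$, of the inclusion of $P$, together with an internal family of isomorphisms $T_{y,t}:b(y,\sigma)\to b(y_t,\sigma)$. We require that $T_{y,t}$ be continuous in $t$, that $T_{y,0}=\mathrm{id}$ and that $T_{y,t}(y)=y_t$.

\begin{lemma}\label{lem:slide}
Let $x$ be conic and let $P\subset b(x,\rho)$ be an internal set of central points. For some $\sigma\gg\rho'$ there is a $\sigma$-slide of $P$, through central points of $b(x,\rho)$, which ends in $B(x,\rho')$ and keeps $P\cap B(x,\rho')$ inside $B(x,\rho')$.
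\end{lemma}
\begin{proof}
Let $\lambda=\sup_{y\in P}|y-x|$, so that $\lambda\ll\rho$. If $\lambda\lesssim\rho'$ there is nothing to do. Otherwise put $d=\delta(x,\lambda)$. The reduction of $P$ lies in the interior of a closed disc $D$ of the linear space $O=O_d(x,\lambda)$, centered at $0$. Fix a $d$-chart $\chi$ at $(x,\lambda)$.

Cut a radial contraction of $D$ by a fine partition of unity. This gives finitely many standard continuous maps $r_0=\mathrm{id},r_1,\dots,r_m:D\to D$, equal to the identity near $0$, with two properties. The set $r_m(D)$ lies well inside the reduction of $\chi$. The set where $r_k\neq r_{k+1}$ is sent by both maps well inside the reduction of a single $d$-chart $\chi_k$. Let $a_k$ be the coordinate on $O$ given by $\chi_k$.

For $y\in P$, let $\bar y$ be the orthogonal projection of $(y-x)/\lambda$ to $\ns{O}$. At step $k$, move the current position of $y$ by the translation
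$$\chi_k(a,z)\longmapsto\chi_k\big(a+t\lambda\,(a_k(r_{k+1}\bar y)-a_k(r_k\bar y)),\,z\big),$$
and do not move it if $r_k\bar y=r_{k+1}\bar y$. After this step its reduction is $\st(r_{k+1}\bar y)$. Finally move $\chi(a,z)$ to $\chi(0,z)$, again by translations.

This is a $\lambda$-slide, and $|y_t-x|\lesssim|y-x|$. The points stay central: at scales $\gg\lambda$ their balls do not change, at scale $\lambda$ their reductions stay in $O$, and at smaller scales we use the isomorphisms $T_{y,t}$.

The end points have the form $\chi(0,z)$ with $|z|\ll\lambda$. Let $\lambda_1\ll\lambda$ be the supremum of their distances to $x$, and suppose that $\lambda_1\gg\rho'$. At scale $\lambda_1$, the chart $\chi$ reduces to a homeomorphism onto $\C^N$. The lowest stratum at $(x,\lambda_1)$ contains two distinct leaves of it, one through $x$ and one through an end point. As this stratum is connected, its dimension exceeds $d$. Thus $\delta(x,\lambda_1)>\delta(x,\lambda)$, and the construction stops after at most $2N+1$ repetitions.
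\end{proof}

A map $U\to F$ is called an \emph{equivalence} if, for every internal polyhedron, it induces a bijection between the homotopy classes of maps from that polyhedron to $U$ and to $F$. Polyhedra need not be compact.

\begin{cor}\label{cor:core}
Let $x$ be conic. Let $K\subset O_i(x,\rho')$ be a compact polyhedron which is a strong deformation retract, and put $\kappa(a)=x+\rho'a$ for $a\in\ns{K}$.
\begin{enumerate}
\item Every map from an internal polyhedral pair $(U,V)$ to $(F_i(x),\kappa(\ns{K}))$ is homotopic in $F_i(x)$, relative to $V$, to a map into $\kappa(\ns{K})$. In particular $\kappa$ is an equivalence.
\item Let $y$ be conic and let $\varphi:b(y,\rho)\to b(x,\rho)$ be an isomorphism. There is an isomorphism $\psi$, at a scale $\gg\rho'$, which maps $B(y,\rho')$ onto $B(x,\rho')$. It is homotopic to $\varphi$ in $F_i(x)$ on internal subsets of $F_i(y)\cap B(y,\rho')$. If $(y,\varphi)$ varies in an internal family, so does $\psi$.
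\item If $A$ is $\rho$-homogeneous and contains $x$, then every connected internal subset of $F_i(A)$ is $\rho'$-homogeneous.
\end{enumerate}
\end{cor}
\begin{proof}
Write $O=O_i(x,\rho')$. The set $F^0=F_i(x)\cap B(x,\rho')$ consists of the points with reduction in $O$. The slides of Lemma \ref{lem:slide} preserve $\delta(\cdot,\rho')$, hence $F_i(x)$.

(1) Sliding the image of $U$ gives a homotopy which maps $(U\times\{1\})\cup(V\times[0,1])$ into $F^0$. This set is a strong deformation retract of $U\times[0,1]$. So our map is homotopic, relative to $V$, to a map into $F^0$. Now apply a standard tubular retraction onto $O$, and then the deformation of $O$ onto $K$.

(2) Slide the point $\varphi(y)$, or the internal set of all these points, and put $\psi=T_{\varphi(y),1}\circ\varphi$. The homotopy is $T_{\varphi(y),t}\circ\varphi$.

(3) Let $P$ be the subset. For each of its points, choose internally a point of $A$ at distance $\ll\rho$. The isomorphisms attached to $A$ carry $P$ to an internal subset of $F_i(x)$, which we slide into $F^0$. Its reduction is then a compact subset of $O$, covered by finitely many $i$-charts. The translations in these charts show that $P$ is a finite union of internal $\rho'$-homogeneous sets. Merge those whose balls are isomorphic. Two points at distance $\ll\rho'$ now belong to the same piece, so the pieces are disjoint and open in $P$. As $P$ is connected, there is only one.
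\end{proof}

\subsection{Families of jets}
Fix a positive infinitesimal $\tau$. Let $J_k\simeq\C^{Nk}$ be the space of polynomial maps $s:\C\to\C^N$ of degree at most $k$ with $s(0)=0$. The group $\C^*$ acts on it by $s(t)\mapsto s(\lambda t)$. For a compact set $Q\subset J_k$, put $Q(\tau)=\{s(\tau):s\in\ns{Q}\}$. A \emph{partition} is a finite partition into smooth, connected, locally closed subvarieties, called strata.

\begin{prop}\label{prop:families}
Let $\ell\in\N$. There is a finite set of rational \emph{levels} in $[0,\ell]$, common to $X$ and $X'$ and containing the integers, and for each level $q$ a $\C^*$-invariant partition $\cS_q$ of $J_{\lfloor q\rfloor}$, with the following properties. Let $S\in\cS_q$ and $\rho=\tau^q$.
\begin{enumerate}
\item For compact connected $Q\subset S$, the set $Q(\tau)$ is $\rho$-homogeneous.
\end{enumerate}
If $q<\ell$, let $q'$ be the next level, let $r$ be its denominator, let $\rho'=\tau^{q'}$, and put
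$$\cO_i=\{(s,a)\in S\times\C^N:\ a\in O_i(s(\tau),\rho')\}.$$
\begin{enumerate}\setcounter{enumi}{1}
\item If $s\in\ns{S}$ and $\st s\in S$, then $s(\tau)$ is conic, and $O_i(s(\tau),\rho')$ is the fiber of $\cO_i$ over $\st s$.
\item The set $\cO_i$ is a smooth, locally closed subvariety, invariant under
\begin{equation}\label{eq:action}
(s(t),a)\longmapsto\big(s(e^{\sqrt{-1}\,\theta}t),\,e^{\sqrt{-1}\,q'\theta}a\big),\qquad\theta\in\R.
\end{equation}
In particular $\mu_r$ acts by scalars on its fibers. The map $\cO_i\to S$ is a submersion and is $\mu_r$-equivariantly locally trivial. If $r>1$, then $S\times\{0\}$ lies in a single $\cO_i$.
\item For compact connected $R\subset\cO_i$, the set $\{s(\tau)+\rho'a:(s,a)\in\ns{R}\}$ is $\rho'$-homogeneous.
\end{enumerate}
If $r>1$, then $\cS_{q'}$ refines $\cS_q$. If $r=1$, it refines the partition of $J_{q'}=J_{q'-1}\times\C^N$ by the sets $\cO_i$.
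\end{prop}
\begin{proof}
Let $f\in\bigcup\mathcal F_j$ and $|\nu|\le\ord f$. The conditions $\ord_tf_\nu(s(t))\ge e$ define a decreasing, hence stationary, sequence of invariant algebraic subsets of $J_k$. So there is an invariant partition on whose strata all these orders are constants $e_\nu\le\infty$. Our partitions will refine it. For $s$ as in (2) and $e_\nu<\infty$, we have
$$f_\nu(s(\tau))=\big(c_\nu(\st s)+o(1)\big)\tau^{e_\nu},$$
where $c_\nu$ is a polynomial of weight $e_\nu$ without zeros on the stratum.

Include among the levels all the numbers $(e_\nu-e_{\nu'})/(|\nu'|-|\nu|)$ which lie in $[0,\ell]$. At intermediate scales the initial forms \eqref{eq:init} are then homogeneous, so $s(\tau)$ is conic. At the scale $\rho'$ they are proportional to $\sum c_\nu(\st s)a^\nu$, the sum being over those $\nu$ which minimize $e_\nu+q'|\nu|$. Thus $Z^j(s(\tau),\rho')$ is the fiber over $\st s$ of an algebraic set $\cZ^j\subset S\times\C^N$. This set is invariant under \eqref{eq:action}, even for complex $\theta$.

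We construct $\cS_q$ by increasing induction. Property (1) is trivial for $q=0$ and is preserved by refinement. Assume that it holds at level $q$. By Noetherian induction it suffices to obtain (2) and (3) over a dense invariant open subset of $S$.

Let $\cZ^\circ\subset\cZ^j$ be the family of the sets $Z^\circ$ from the proof of Proposition \ref{prop:strata}. By Theorem \ref{thm:ver} we may assume that $(\cZ^j,\cZ^\circ)$ is locally trivial over $S$. Let $Q\subset S$ be a small closed ball centered at $s_0$, and let $s\mapsto a(s)$ be a continuous section of $\cZ^\circ$ over $Q$. Put $y(s)=s(\tau)+\rho'a(s)$. We claim that the condition $\delta(y(s),\rho')\le2j$ holds for all $s\in\ns{Q}$ or for none.

By (1) and Corollary \ref{cor:core}(2), there is an internal family of isomorphisms $\psi_s$ mapping $B(s(\tau),\rho')$ onto $B(s_0(\tau),\rho')$. Consider the internal function
$$d(s)=\dist\big((\psi_s(y(s))-s_0(\tau))/\rho',\ \ns{O}_{\le2j}(s_0(\tau),\rho')\big).$$
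If the condition holds, $d(s)$ is infinitesimal. If it fails, $O_{\le2j}(s(\tau),\rho')$ misses the component of $\cZ^\circ_{\st s}$ through $a(\st s)$. By local triviality and compactness, the rest of $\cZ^j_{\st s}$ stays at a distance from $a(\st s)$ which is bounded below on $Q$. Then $d(s)>\varepsilon$ for a standard $\varepsilon>0$ independent of $s$. So the condition defines an internal subset of $\ns{Q}$. It depends only on $b(y(s),\rho')$, so this subset is open and closed. The claim follows.

Consequently $\cO_{2j}\cap\cZ^\circ$ is a union of connected components of $\cZ^\circ$, and (2) holds by Proposition \ref{prop:strata}. The sets $\cO_{\le i}$ are unions of closures of such components, so they are algebraic and invariant. Shrink $S$ to obtain smoothness, submersivity and the assertion on the zero section. Then apply Theorem \ref{thm:ver} to $\cO_i/\mu_r$ and its zero section, if it has one. For $r>1$ the action is free off this section, so the trivializations lift equivariantly. This gives (3).

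Let $Q$ be the projection of $R$ to $S$. By (2), the set in (4) is a connected internal subset of $F_i(Q(\tau))$. So (4) follows from Corollary \ref{cor:core}(3). Finally, (4) gives (1) at level $q'$: for the strata of $\cS_q$ if $r>1$, and for the components of the sets $\cO_i$ if $r=1$.
\end{proof}

\section{Loops of jets}\label{sec:loops}
\subsection{Transport along a homogeneous homotopy}
\begin{defn}
A \emph{bounded loop} in a subvariety $S\subset J_k$ is an internal loop $c$ in $\ns{Q}$, for some compact connected $Q\subset S$, whose base point is standard. Evaluation at $\tau$ gives a loop $c(\tau)$ in $\ns{\C}^N$.

Two bounded loops $c$ (for $X$) and $c'$ (for $X'$) in $J_{\lfloor q\rfloor}$ are \emph{$q$-related} if $h\circ c(\tau)$ and $c'(\tau)$ are joined by a free homotopy with $\tau^q$-homogeneous image. Taking the identity in place of $h$, we obtain the same notion for two loops on the same side.
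\end{defn}

Let $q<\ell$, and let $c,c'$ be $q$-related bounded loops in strata $S\in\cS_q$ and $S'\in\cS'_q$. We keep the notation of Proposition \ref{prop:families}. We may take the compact sets $Q,Q'$ invariant under the unit circle. Let $A$ be the union of $h(Q(\tau))$, $Q'(\tau)$ and the image of the homotopy. It is $\rho$-homogeneous.

Fix $i$. The fibers of $\cO_i$ retract onto compact subsets, and $Q$ is covered by finitely many trivializing sets. Applying these retractions in turn, with cut-off functions, we get a standard fiberwise deformation of $\cO_i|_Q$ into a compact subset. Let $(s,a)\mapsto(s,\eta_s(a))$ be its end map. Define
$$e:\ns{(\cO_i|_Q)}\to F_i(Q(\tau)),\qquad e(s,a)=s(\tau)+\rho'\eta_s(a).$$

On the fiber over any $s\in\ns{Q}$, the map $e$ is an equivalence to $F_i(s(\tau))$. Indeed, a local trivialization moves a compact deformation retract of the fiber over $\st s$, by an infinitesimal amount, to a deformation retract of the fiber over $s$. Its composite with $e$ is homotopic to the map $\kappa$ of Corollary \ref{cor:core}.

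Let $T=c^*\cO_i$ and $T'=c'^*\cO'_i$. These are internal bundles over the circle. Their fibers over the base point come from standard varieties $O$ and $O'$.

\begin{prop}\label{prop:transport}
There is an internal fiber homotopy equivalence $f:T\to T'$ such that:
\begin{enumerate}
\item $h\circ e$ and $e'\circ f$ are homotopic in $F_i(A)$;
\item the restriction of $f$ to $\ns{O}$, and the monodromy of $T$, are homotopic to restrictions of internal bi-Lipschitz homeomorphisms of $\ns{\C}^N$, which map $\ns{O}$ onto $\ns{O'}$ and onto $\ns{O}$ respectively.
\end{enumerate}
The Lipschitz constants in (2) may be infinite.
\end{prop}
\begin{proof}
Divide the annulus by an internal grid, so fine that the homotopy varies by $\ll\rho$ on each square. For a vertex $v$, let $F(v)$ be the set $F_i$ of its image. Then $F(v)$ is the same set for all four vertices of a square.

Let $x$ be the base point of $c(\tau)$, and take $K\subset O$ and $\kappa$ as in Corollary \ref{cor:core}. Choose an internal family of isomorphisms $\varphi_v$ from $b(x,\rho)$ to the balls at the vertices, with $\varphi_v=h$ at the initial base vertex. Each $\kappa_v=\varphi_v\kappa:\ns{K}\to F(v)$ satisfies Corollary \ref{cor:core}(1). We may apply this property at all vertices at once: transport the data to $F_i(x)$ by the maps $\varphi_v^{-1}$ and take their disjoint union. Hence all the choices below are internal.

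Consider a row of the grid, with vertices $v_m$ in cyclic order. A \emph{telescope} over it is the union of the mapping cylinders of homotopy equivalences $g_m:U_m\to U_{m+1}$, together with a map which sends the $m$-th cylinder to $F(v_m)$ and is an equivalence on $U_m$. Thus $(T,he)$ and $(T',e')$ are telescopes over the first and the last row. A telescope is \emph{reduced} if $U_m=\ns{K}$ and the map on $U_m$ is $\kappa_m=\kappa_{v_m}$. Deforming each $\kappa_m$ into the image of $\kappa_{m+1}$, we obtain a reduced telescope over every row.

Take a telescope $(U_m,g_m)$, and a reduced telescope with maps $\tilde g_m$ over the same or an adjacent row. Deform the map on $U_m$ to a map $\kappa_mf_m$. Then $f_m:U_m\to\ns{K}$ is a homotopy equivalence. These deformations and the two cylinders give a homotopy from $\kappa_{m+1}\tilde g_mf_m$ to $\kappa_{m+1}f_{m+1}g_m$. Deform it, relative to its ends, into the image of $\kappa_{m+1}$. We obtain a homotopy $\tilde g_mf_m\simeq f_{m+1}g_m$. Together these data define a homotopy equivalence of telescopes over the circle, which commutes with their maps to $F_i(A)$ up to homotopy.

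Apply this to $T$ and the first row, to each pair of consecutive rows, and to $T'$ and the last row. Composing, and inverting the last equivalence, gives $f$ and (1).

For adjacent vertices $v,w$, the map $g:\ns{K}\to\ns{K}$ attached to the edge satisfies $\kappa g\simeq\varphi_w^{-1}\varphi_v\kappa$. Apply Corollary \ref{cor:core}(2) to $\varphi_w^{-1}\varphi_v$. The reduction of the resulting $\psi$ is a bi-Lipschitz homeomorphism of $(\C^N,O)$, and its restriction to $\ns{K}$ is homotopic to $g$ in $\ns{O}$. Being homotopic to the restriction of an internal bi-Lipschitz homeomorphism is an internal property, stable under composition. By internal induction it holds for the composite along any path of the grid. Corollary \ref{cor:core}(2) applies in the same way to the comparison of $O'$ with $K$ at the final base vertex. This proves (2).
\end{proof}

\subsection{Crossing a non-integer level}
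We recall the Reidemeister trace, see \cite{Geo02}. Let $g$ be a cellular self-map of a finite complex. Each diagonal coefficient of the chain map of $g$ on the universal cover defines an integral combination of free homotopy classes of loops in the mapping torus of $g$. The alternating sum of these combinations over all cells is the \emph{Reidemeister trace}. It is invariant under homotopy, and under conjugation by homotopy equivalences. So a bundle $T$ over the circle, with fiber of finite homotopy type, has a trace $\mathcal R(T)$ which is preserved by fiber homotopy equivalences.

\begin{prop}\label{prop:nielsen}
If the level $q'$ following $q$ is not an integer, then $q$-related bounded loops in strata of $\cS_q$ and $\cS'_q$ are $q'$-related.
\end{prop}
\begin{proof}
Choose $i$ such that $S\times\{0\}\subset\cO_i$. The group $\mu_r$, with $r>1$, acts on the bundle $T$, freely outside the zero section $\omega_0$. By equivariant triangulation, $O$ is equivariantly homotopy equivalent to a finite $\mu_r$-complex with one fixed vertex, whose other cells are permuted freely. Represent the monodromy by an equivariant cellular map. The fixed vertex contributes $[\omega_0]$ to the trace, and $\mu_r$ permutes the contributions of the other cells. Hence
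$$\mathcal R(T)=[\omega_0]+\sum_{\zeta\in\mu_r}\zeta\mathcal R_1,\qquad
\mathcal R(T')=\epsilon\,[\omega_0']+\sum_{\zeta\in\mu_r}\zeta\mathcal R_1' .$$
Here $\epsilon=1$ if $S'\times\{0\}\subset\cO'_i$, and the term is absent otherwise. By transfer these formulas hold for our internal bundles.

By \eqref{eq:action}, any loop $\omega$ in $T$ is freely homotopic to $\zeta\omega$ in $\ns{(\cO_i|_Q)}$, and likewise for $T'$. Let $P\subset F_i(A)$ be the union of the images of $he$, of $e'$, and of the homotopy of Proposition \ref{prop:transport}(1). It is an internal set. Push both traces to the internal free $\Z/r$-module on the free homotopy classes of loops in $P$. Since $f_*\mathcal R(T)=\mathcal R(T')$, we obtain
$$[he\,\omega_0]=\epsilon\,[e'\omega_0'].$$
So $\epsilon=1$, and the two loops are homotopic in $P$. The image of a homotopy is connected, hence $\rho'$-homogeneous by Corollary \ref{cor:core}(3). Finally, Proposition \ref{prop:families}(4) shows that $e\omega_0$ and $e'\omega_0'$ are joined to $c(\tau)$ and $c'(\tau)$ by $\rho'$-homogeneous homotopies.
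\end{proof}

\section{An invariance theorem for bi-Lipschitz maps}
\subsection{Truncated arcs}
\begin{thm}\label{thm:main}
Let $h:(X,x)\to(X',x')$ be an outer bi-Lipschitz homeomorphism of complex analytic germs. Let $\fa_1,\dots,\fa_p$ and $\fa'_1,\dots,\fa'_p$, with $p\ge0$, be proper ideals such that $|\fa'_l|\circ h\asymp|\fa_l|$. Then, for all $n\in\N$ and $m\in\N^p$,
$$\beta\big(\pi_n\Cont^m(\fa)\big)=\beta\big(\pi_n\Cont^m(\fa')\big).$$
\end{thm}

\begin{proof}
\emph{Step 1: embedding.} Replace each germ by the graph of a system of generators of its ideals. The functions $|\fa_l|$ and $|\fa'_l|$ become distances to coordinate subspaces. Extend $h$ and $h^{-1}$ to Lipschitz maps $H$ and $H'$ of the ambient spaces. As in \cite{Sam16}, the map
$$(y,z)\longmapsto\big(y-H'(z+H(y)),\ z+H(y)\big)$$
is a bi-Lipschitz homeomorphism of their product, and it sends $(y,0)$ to $(0,h(y))$ for $y\in X$. So we may work under Assumption \ref{ass}.

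Put $D=\pi_n\Cont^m(\fa)\subset J_n$ and $n_1=\max(n,m_1,\dots,m_p)$. Let $\ell\ge n_1$ be given by strong approximation to order $n_1$, for both germs. We use Proposition \ref{prop:families} with this $\ell$.

Write $D$ as a disjoint union of smooth, locally closed subvarieties. Let $M_n$ be the direct sum of their constant sheaves extended by zero, viewed as a complex of mixed Hodge modules on $J_n$. For $k<n$, let $M_k$ be its direct image with proper supports on $J_k$. If $M_k$ has locally constant cohomology on a stratum $U$, put
$$[M_k|U]=\sum_{a,w}(-1)^a\,[\Gr^W_w\mathcal H^a(M_k|U)]\,(-u)^w\ \in K(U)[u^{\pm1}],$$
where $K(U)$ is the Grothendieck group of local systems. For a loop $c$ in $U$, let $\tr_k(c)$ be the trace of its monodromy on this class. Recall that a class in $K(U)$ is determined by its traces.

We prove the following statement by decreasing induction on the level $q\le n$.

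\begin{quote}
$(P_q)$ Let $k=\lfloor q\rfloor$. There are refinements of $\cS_q$ and $\cS'_q$, along which $M_k$ and $M'_k$ have locally constant cohomology, such that $q$-related bounded loops in their strata have the same trace $\tr_k$. This includes pairs of loops on the same side.
\end{quote}

The space $J_0$ is a point. Its constant loops are $0$-related, and their traces are $\beta(D)$ and $\beta(D')$. So $(P_0)$ is the theorem.

\emph{Step 2: the level $n$.} Call $s\in J_\ell$ \emph{good} if $b(s(\tau),\tau^\ell)$ contains a point $y\in X$ with $\alpha_l(y)\asymp\tau^{m_l}$ for all $l$. This depends only on the isomorphism class of the ball. The $\ell$-jet of an arc of $\Cont^m(\fa)$ is good. Conversely, a good jet satisfies the equations of $X$ modulo $t^{\ell+1}$ and has the prescribed orders of contact. So $D$ is the set of truncations of good jets.

Choose the partitions compatible with $D$ and $D'$. Then $\tr_n$ is $1$ on loops in $D$ and $0$ on the others. The base points $s,s'$ of two $n$-related loops are $n$-related, as constant loops. Suppose that $s$ has a good extension $\tilde s$. We show, for increasing levels $q\ge n$, that $\pi_{\lfloor q\rfloor}\tilde s$ is $q$-related to an extension of $s'$.

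If the next level $q'$ is not an integer, use Proposition \ref{prop:nielsen}. If it is, let $a\in O_i$ be the next coefficient of $\tilde s$, and apply Proposition \ref{prop:transport} to the constant loops. Take the reduction of $e'f(a)$ as the next coefficient on the other side. The extended jets are $q'$-related by Corollary \ref{cor:core}(3) and Proposition \ref{prop:families}(4).

At level $\ell$ we obtain a good extension of $s'$. By symmetry, $s\in D$ if and only if $s'\in D'$. This proves $(P_n)$.

\emph{Step 3: a class on each $\cO_i$.} Assume $(P_{q'})$, where $q'\le n$ follows $q$. If $q'$ is not an integer, $(P_q)$ follows from Proposition \ref{prop:nielsen}, with the same partitions. So let $q'=k+1$, and fix $S\in\cS_q$ and $i$. The smooth variety $\cO_i\subset J_{k+1}$ is a union of strata of $(P_{q'})$.

We claim that there is a class $\xi_i\in K(\cO_i)[u^{\pm1}]$, made of local systems of Hodge type, which restricts to $[M_{k+1}|U]$ on each of these strata $U$.

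If two standard loops in these strata are freely homotopic in $\cO_i$, they are $q'$-related by Proposition \ref{prop:families}(4). So they have equal traces. Let $U$ be the dense stratum of a component $\cO$ of $\cO_i$. The map $\pi_1(U)\to\pi_1(\cO)$ is onto, and the character of each coefficient of $[M_{k+1}|U]$ factors through it.

Write this coefficient as $\sum n_\Lambda[\Lambda]$, with distinct irreducible $\Lambda$ and $n_\Lambda\neq0$. For $z$ in the kernel and $y$ in the group algebra of $\pi_1(U)$, we get
$$\sum n_\Lambda\tr\big(y(z-1),\Lambda\big)=0.$$
The image of the group algebra is a product of simple algebras, one for each $\Lambda$, and this trace form is non-degenerate on it. Hence $z$ acts trivially, and each $\Lambda$ extends to $\cO$.

A multiple of $\Lambda$ underlies a variation on $U$. Its intermediate extension to $\cO$ is a shifted local system, hence again a variation. This defines $\xi_i$. Any loop in another stratum of $\cO$ is homotopic in $\cO$ to a loop in $U$, so $\xi_i$ has the required traces there too. The claim is proved.

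Refine the partition of $S$ so that the direct images of the finitely many variations involved, from the sets $\cO_i$ and from their strata, have locally constant cohomology. By Remark \ref{rem:type}, the weight graded pieces of the direct image of a variation depend only on its local system and its weight. By additivity, a loop $c$ in a stratum therefore satisfies
\begin{equation}\label{eq:push}
\tr_k(c)=\sum_i\wtr(c^*\xi_i).
\end{equation}
Here $\wtr$ is $\Z[u^{\pm1}]$-linear. For a subquotient $\Lambda$ of the pull-back to $T=c^*\cO_i$ of a local system of Hodge type, it is defined by
$$\wtr(\Lambda)=\sum_{a,j}(-1)^a\tr\big(c,\Gr^W_jH^a_c(O,\Lambda)\big)(-u)^j,$$
where $O$ is the fiber of $T$. Exact sequences of such subquotients split over $O$. So, by Remark \ref{rem:type}, the monodromy preserves their weight filtrations and $\wtr$ is additive.

\emph{Step 4: comparison.} Let $c,c'$ be $q$-related bounded loops in the refined strata. Fix $i$, and let $f:T\to T'$ be given by Proposition \ref{prop:transport}. We first show that every internal loop $\omega$ in $T$ satisfies
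\begin{equation}\label{eq:char}
\tr(\omega,\xi_i)=\tr(f\omega,\xi'_i).
\end{equation}

The loop $\eta\omega$ lies in a standard compact subset of a component $\cO$ of $\cO_i$. Choose a finite connected graph $\Gamma$ in the dense stratum of $\cO$ such that $\pi_1(\Gamma)\to\pi_1(\cO)$ is onto. Choose a compact deformation retract $R$ of $\cO$ containing both sets. By transfer, $\eta\omega$ is homotopic in $\ns{R}$ to a bounded loop $\omega_1$ in $\ns{\Gamma}$. Define $\omega_1'$ from $f\omega$ in the same way.

The loops $he\,\omega$ and $e'f\omega$ are homotopic in $F_i(A)$. By Corollary \ref{cor:core}(3) and Proposition \ref{prop:families}(4), the loops $\omega_1$ and $\omega'_1$ are $q'$-related. So \eqref{eq:char} follows from $(P_{q'})$.

The rest of the argument uses only \eqref{eq:char} and Proposition \ref{prop:transport}(2). These are internal statements, so by transfer we may treat $c$, $c'$ and $f$ as ordinary maps. By \eqref{eq:char}, $f$ identifies the classes $c^*\xi_i$ and $c'^*\xi'_i$. Let $\Lambda\simeq f^*\Lambda'$ be an irreducible local system which occurs in them with non-zero coefficient. Its restrictions to $O$ and $O'$ are of Hodge type. Replacing $\Lambda$ by a multiple, we may assume that they underlie variations of weight $0$.

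The map $f$ gives an isomorphism $H_*(O,\Lambda)\simeq H_*(O',\Lambda')$ which commutes with the monodromies. By Poincar\'e duality we get the same for $H^*_c$. In particular the monodromy preserves both weight filtrations. By Proposition \ref{prop:transport}(2), this isomorphism and the monodromy are induced by bi-Lipschitz homeomorphisms of $\C^N$ together with isomorphisms of local systems. The locally constant orientation signs are absorbed in the latter.

Proposition \ref{prop:trace} now gives $\wtr(\Lambda)=\wtr(\Lambda')$. By \eqref{eq:push}, $\tr_k(c)=\tr_k(c')$. This proves $(P_q)$ and the theorem.
\end{proof}

For a holomorphic germ $f:(X,x)\to(\C,0)$ and $n\ge m\ge1$, put
$$\mathcal X_{m,n}(f)=\pi_n\{\gamma\in\L(X,x):\ f(\gamma(t))=t^m+\cdots\}.$$
The group $\mu_m$ acts on this set by $\gamma(t)\mapsto\gamma(\zeta t)$. We define $\beta^{\mu_m}$ like $\beta$, with dimensions replaced by classes of representations of $\mu_m$.

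\begin{thm}\label{thm:mon}
Let $h$ be as in Theorem \ref{thm:main}, and let $f,f'$ be holomorphic germs vanishing at $x,x'$ with $f=f'\circ h$. Then
$$\beta^{\mu_m}(\mathcal X_{m,n}(f))=\beta^{\mu_m}(\mathcal X_{m,n}(f')).$$
\end{thm}
\begin{proof}
We follow the previous proof with $\fa=(f)$ and $\fa'=(f')$, so that $f$ and $f'$ become coordinates. Let $\ac:D\to\C^*$ be the leading coefficient of $f\circ\gamma$. A rational representation $\Lambda$ of $\mu_m$ defines a variation of weight $0$ on $\C^*$. In the definition of $M_n$, replace the constant sheaf by $\ac^*\Lambda$.

Only $(P_n)$ needs a new argument. We must show that, for $n$-related loops $c$ in $D$ and $c'$ in $D'$, the loops $\ac\circ c$ and $\ac\circ c'$ have the same winding number. These are the winding numbers of $f\circ c(\tau)$ and $f'\circ c'(\tau)$.

By homogeneity, each ball $b(y,\tau^n)$ along $c(\tau)$ contains a point of $X$ at which $|f|\asymp\tau^m$. Since $f=f'\circ h$ on $X$ and $n\ge m$, we get $|f'\circ h-f|\ll|f|$ along $c(\tau)$. For the same reason $f'$ does not vanish on the homotopy from $h\circ c(\tau)$ to $c'(\tau)$. So the winding numbers agree.

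Since $D\simeq(\mathcal X_{m,n}(f)\times\C^*)/\mu_m$, the resulting invariant $\tr_0$ equals
$$(u^2-1)\dim\big(\beta^{\mu_m}(\mathcal X_{m,n}(f))\otimes\Lambda\big)^{\mu_m}.$$
As $\Lambda$ varies, these polynomials determine $\beta^{\mu_m}$.
\end{proof}

\subsection{Motivic measure, zeta functions and discrepancies}
We now take the germs and ideals to be algebraic, and the germs of pure dimension $d$. The map $\beta$ extends to the completed Grothendieck ring, with $\beta(\LL)=u^2$. By Artin approximation, formal and convergent arcs have the same truncations.

\begin{cor}\label{cor:measure}
Under the assumptions of Theorem \ref{thm:main},
$$\beta\big(\mu(\Cont^m(\fa))\big)=\beta\big(\mu(\Cont^m(\fa'))\big).$$
In particular, the Poincar\'e realizations of $\mu(\L(X,x))$, of the series $\sum_n[\pi_n\L(X,x)]T^n$, and of the motivic zeta function $\sum_m\mu(\Cont^m(\fa))T^m$ are bi-Lipschitz invariants. For $f:(\C^d,0)\to(\C,0)$, the equivariant Poincar\'e realization of $\sum_m[\mathcal X_{m,m}(f)]\LL^{-md}T^m$ is invariant under bi-Lipschitz right equivalence.
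\end{cor}
\begin{proof}
By \cite[Theorem 7.1]{DL99}, $\mu(\Cont^m(\fa))$ is the limit of $[\pi_n\Cont^m(\fa)]\LL^{-(n+1)d}$. Apply Theorems \ref{thm:main} and \ref{thm:mon}.
\end{proof}

\begin{cor}\label{cor:mld}
Let $h$ be as in Theorem \ref{thm:main}, with $X,X'$ irreducible, and let $\fa,\fa'$ be non-zero proper ideals with $|\fa'|\circ h\asymp|\fa|$.
\begin{enumerate}
\item For $c\ge0$, the Mather minimal log discrepancies of $(X,\fa^c)$ at $x$ and of $(X',\fa'^{\,c})$ at $x'$ are equal.
\item If $X$ and $X'$ are smooth, the fibers over $x$ and $x'$ of the $n$-th jet schemes of $V(\fa)$ and $V(\fa')$ have the same virtual Poincar\'e polynomial. Hence they have the same dimension and the same number of components of that dimension.
\item If moreover $V(\fa)$ and $V(\fa')$ are normal complete intersections, their minimal log discrepancies at $x$ and $x'$ are equal. If the singularities are isolated, one is terminal, canonical or log canonical if and only if the other is.
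\end{enumerate}
\end{cor}
\begin{proof}
The number in (1) is $\inf_m(\operatorname{codim}\Cont^m(\fa)-cm)$, see \cite{Ish13}. By the change of variables formula on a log resolution, this codimension is $-\frac12\deg\beta(\mu(\Cont^m(\fa)))$. So (1) follows from Corollary \ref{cor:measure}.

The fiber in (2) is the complement in $\pi_n\L(X,x)$ of the disjoint sets $\pi_n\Cont^m(\fa)$, $m\le n$. So (2) follows from Theorem \ref{thm:main}.

On a smooth variety, Mather discrepancies are the usual ones. By inversion of adjunction \cite{EMY03,EM04}, the number in (3) is the number in (1) for $c=\operatorname{codim}V(\fa)$. For an isolated singularity, the three properties mean that it is $>1$, $\ge1$ and $\ge0$ respectively.
\end{proof}

\begin{rem}\label{rem:hodge}
One cannot replace $\beta$ by the Hodge--Deligne polynomial, nor therefore by the class in the Grothendieck ring. We use cones with diffeomorphic links, as in \cite{BFSV20}.

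Let $V$ be a smooth quartic surface. Let $V'$ be the blow-up of $\mathbb P^2$ at $21$ points, embedded by $kH-\sum E_i$ with $k$ large and odd. Both surfaces are simply connected with $b_2=22$, and both polarizations are primitive. Moreover $w_2(V)=0$, and $w_2(V')$ is the reduction of the polarization. So the links of the two affine cones are simply connected spin $5$-manifolds with $H_2=\Z^{21}$. They are diffeomorphic by \cite{Sma62}, and the radial extension of a diffeomorphism is outer bi-Lipschitz.

The arcs centered at the vertex of the cone over $V$ have measure $(\LL-1)[V]/(\LL^3(\LL^3-1))$, and likewise for $V'$. But $h^{2,0}(V)=1$ and $h^{2,0}(V')=0$.
\end{rem}

\begin{rem}\label{rem:real}
The arcs centered at the origin of the curve $y^3=x^4$ have measure $(\LL-1)/(\LL(\LL^3-1))$, whereas for a line the measure is $\LL^{-1}$. This holds both over $\C$ and for the real measure of \cite{CFKP19}. The complex curve is inner bi-Lipschitz homeomorphic to a line, so Theorem \ref{thm:main} fails for the inner metric. The real curve is a $C^1$ graph, so the theorem fails over $\R$ even for the outer metric. In the real case a further hypothesis, such as the arc-analyticity used in \cite{CFKP19}, is therefore necessary.
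\end{rem}

\end{document}
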